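\documentclass[12pt]{amsart}
\usepackage{times}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{conjA}{Conjecture A$_d$}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sp}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\codim}{codim}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\kb}{\overline{k}}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}

\title{Artin's Conjecture for Quartics via Weighted Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

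\begin{document}

\begin{abstract}
We prove that a quartic form in at least $17$ variables over a $p$-adic field has a nontrivial zero whenever the residue field has odd order at least $2500$. In particular, Artin's conjecture in degree four holds over $\Q_p$ for every $p>2500$. The proof minimises a weight over integral models of the quartic that are complete intersections in weighted projective spaces.
\end{abstract}

\maketitle

\section{Introduction}

A basic question in Diophantine geometry is how many variables force a form over a $p$-adic field to have a zero. The reduced norm of a central division algebra of degree $d$ is a form of degree $d$ in $d^2$ variables with only the trivial zero. Artin predicted that this example is extremal:

\begin{conjA}
Let $K$ be a finite extension of $\Q_p$. Every form of degree $d$ over $K$ in more than $d^2$ variables has a nontrivial zero over $K$.
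\end{conjA}

Conjecture A$_d$ is classical for $d=2$ and holds for $d=3$ \cite{Lew52}. It first fails for $d=4$, by Terjanian's quartic in $18$ variables over $\Q_2$ \cite{Ter66}. On the other hand, Ax and Kochen \cite{AK65} proved that for each $d$ it holds over $\Q_p$ for all but finitely many $p$. The problem is then to bound the exceptional primes; see the survey \cite{HB10c}. For $d=4$, the only explicit bound that we know in the literature is Brown's \cite{Bro78}, which is a tower of exponentials. Our main theorem is the following.

\begin{theorem}\label{main}
Let $K$ be a finite extension of $\Q_p$ whose residue field has odd order $q\ge2500$. Then every quartic form over $K$ in at least $17$ variables has a nontrivial zero over $K$.
\end{theorem}

There is no hypothesis on the ramification of $K$. Applying the theorem to $\Q_p$ and its unramified extensions gives

\begin{corollary}
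Conjecture A$_4$ holds over $\Q_p$ for every $p>2500$. It holds over the unramified quadratic extension of $\Q_p$ for every $p\ge53$.
\end{corollary}

The main step concerns finite fields. We attach to a quartic a system over the residue field, consisting of at most four quadrics and one weighted quartic. The system satisfies three numerical conditions (Definition \ref{system}), and these suffice to apply Hensel's lemma:

\begin{theorem}\label{finite}
Every minimal system over a finite field of odd order $q\ge2500$ has a nonsingular zero.
\end{theorem}

\begin{remark}
We do not decide Conjecture A$_4$ over $\Q_p$ for the odd primes below $2500$, and we do not treat residue characteristic $2$. The constant $2500=4\cdot25^2$ comes from Weil's bound for curves of genus $25$.
\end{remark}

\emph{Previous results.} Bounds of moderate size are known in degrees $5$, $7$ and $11$, by the method of Birch--Lewis \cite{BL59} and Laxton--Lewis \cite{LL65}. Conjecture A$_5$ was proved for $q\ge47$ in \cite{LY96} and for $q\ge11$ in \cite{Dum17}. Wooley \cite{Woo08} proved A$_7$ for $q>883$ and A$_{11}$ for $q>8053$. This method does not apply in composite degree. For quartics over $\Q_p$ with $p\ge11$, Heath-Brown \cite{HB10a} showed that $121$ variables suffice. He also proved that $r$ quadratic forms in more than $4r$ variables have a common zero when $q\ge(2r)^r$ \cite{HB10b}. The case $r=4$ of the latter problem is contained in Conjecture A$_4$, as one sees by substituting four quadratic forms into an anisotropic quaternary form. Our condition (M1) on quadrics, and its use through tangent spaces of rank loci, come from \cite{HB10b}.

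The idea of the proof is as follows. The classical method chooses a best integral equation for a form $F$ among all linear changes of variables; see \cite{Kol97}, and \cite{DW26} for a recent application to systems of cubics. If the reduction has a geometrically irreducible factor of multiplicity one, then it has a nonsingular zero for large $q$. Otherwise one hopes for a linear factor, which leads to a better equation. In degree four this breaks down when the reduction is a square, or a product of two conjugate quadrics.

In that situation we adjoin the quadrics, divided by a uniformizer $\pi$, as new variables of degree two. The hypersurface becomes a weighted complete intersection
\begin{equation}\label{ci}
Q_1(x)=\pi^{a_1}y_1,\quad\dots,\quad Q_r(x)=\pi^{a_r}y_r,\qquad G(x,y)=0.
\end{equation}
With one quadric, this is the familiar degeneration of quartics to double covers of a quadric \cite{Sha81}. To choose among all presentations (\ref{ci}), we charge $j$ for each division of a form of degree $j$ by $\pi$, and we minimise the total. A minimal presentation cannot be improved by adding divisions, so its equations do not lie in small ideals. It cannot be improved by removing divisions either, and this forces $r\le4$. Thus the special fibre has small degree, however degenerate $F$ is modulo powers of $\pi$.

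\emph{Structure of the note.} Section 2 introduces models and minimal systems. Section 3 contains the proofs. The Appendix supplies some linear algebra and an explicit criterion for the existence of smooth points over a finite field.

\section{Terminology}

Throughout, $K$ is a finite extension of $\Q_p$ with valuation ring $R$, uniformizer $\pi$, and residue field $k$ of odd order $q\ge2500$. We put $n=17$ and $x=(x_1,\dots,x_n)$. The variables $x_i$ have degree one and the variables $y_i$ have degree two. A subscript on a graded ring denotes a graded piece, and $\ell$ denotes the length of an $R$-module.

Varieties are considered over $\kb$. We call a form, subspace or subvariety \emph{rational} if it is defined over $k$, and \emph{conjugate} always refers to the Galois group of $k$. Galois-stable subspaces are rational. A \emph{nonsingular zero} of a list of polynomials is a common zero over $k$ at which their differentials are independent.

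For a quadratic form $\la$, let $W_\la$ be the span of its partial derivatives and let $\ker\la$ be their common zero set. Thus $\dim W_\la=\rk\la$, and a form lies in the ideal $(W_\la)$ exactly when it vanishes on $\ker\la$. For a space $\La$ of quadratic forms, put $W_\La=\sum_{\la\in\La}W_\la$. It suffices to sum over a basis, and $W_\La$ is rational if $\La$ is. Since $q>n$, a rational space $\La$ attains its general rank at a rational member.

\begin{definition}\label{system}
A \emph{system} $(\La,g)$ consists of an $r$-dimensional subspace $\La\subseteq k[x]_2$ and a form $g\in k[x,y_1,\dots,y_r]_4$. For a subspace $W\subseteq k[x]_1$, put $s(W)=\dim(\La\cap(W))$. The system is \emph{minimal} if the following hold.
\begin{itemize}
\item[(M1)] We have $r\le4$, and $\dim W>2s(W)$ whenever $s(W)>0$.
\item[(M2)] The quadratic form $g(0,y)$ vanishes on no $3$-dimensional subspace of $k^r$.
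\item[(M3)] If $W\subseteq k[x]_1$ and $U\subseteq k[x,y]_2$ are subspaces with $g\in(\La,W,U)$, then
\[
\dim W+2\dim U>2s(W)+4.
\]
\end{itemize}
A nonsingular zero of the system is a nonsingular zero of $g$ together with a basis of $\La$.
\end{definition}

Condition (M1) involves only $\La$, and it passes to rational subspaces of $\La$.

\begin{definition}\label{model}
Fix a quartic form $F$ on $K^n$ with coefficients in $R$, and an integer $m>0$. Let $L_0$ be the lattice spanned by the coordinate functions. A \emph{model} $(L,M)$ consists of a lattice $L\supseteq L_0$ in the space of linear forms on $K^n$ and a lattice $M\supseteq L^2$ in the space of quadratic forms. Products of lattices are taken in the polynomial ring. Let $e=e(M)$ be the least integer $e\ge0$ with $\pi^{e-m}F\in M^2$. The \emph{weight} of the model is
\[
w=\ell(L/L_0)+2\,\ell(M/L^2)+4e.
\]
The model is \emph{minimal} if the triple $(w,\,e,\,\ell(M/L^2))$ is lexicographically least.
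\end{definition}

Minimal models exist, because the triple consists of nonnegative integers. Comparison with $(L_0,L_0^2)$ shows that they satisfy
\begin{equation}\label{4m}
w\le4m.
\end{equation}

Given a model, choose a basis $X=(X_1,\dots,X_n)$ of $L$. By the theory of elementary divisors, there are $Q_1,\dots,Q_r\in R[x]_2$, independent modulo $\pi$, and integers $a_i\ge1$ such that
\[
M=L^2+RY_1+\dots+RY_r,\qquad Y_i=\pi^{-a_i}Q_i(X).
\]
Then $\ell(M/L^2)=\sum a_i$. Choose $G\in R[x,y]_4$ with $\pi^{e-m}F=G(X,Y)$. Let $\La$ be the span of the reductions of the $Q_i$, and let $g$ be the reduction of $G$. We call $(\La,g)$ a \emph{reduction} of the model.

\section{Proofs}

We first relate the two notions of minimality.

\begin{proposition}\label{red}
A reduction of a minimal model satisfies {\rm(M1)} and {\rm(M2)}. If $e>0$, it also satisfies {\rm(M3)}.
\end{proposition}

\begin{proof}
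We begin by shrinking $M$. Identify $M/(L^2+\pi M)$ with the space of linear forms in $y$. Let $N\subseteq k^r$ be a subspace of dimension $j$, and let $M'\subseteq M$ be the preimage of the forms vanishing on $N$. Then $(L,M')$ is a model, $\ell(M/M')=j$, and $\pi M\subseteq M'$. Hence $e(M')\le e+2$, and minimality gives $2j\le8$. Taking $N=k^r$ shows that $r\le4$. If $g(0,y)$ vanishes on $N$, then $G(X,Y)\in M'M$. In that case $e(M')\le e+1$, so $2j\le4$. This is (M2).

Next we enlarge the model. Given $W\subseteq k[x]_1$ and $U\subseteq k[x,y]_2$, lift bases of them to elements $l_i\in L$ and $u_i\in M$, and set
\[
L'=L+\sum R\pi^{-1}l_i,\qquad M'=M+L'^2+\sum R\pi^{-1}u_i.
\]
If $Q\in\sum RQ_i$ reduces to an element of $(W)$, then $\pi^{-1}Q(X)$ lies in both $M$ and $L'^2$. Thus $\ell((M\cap L'^2)/L^2)\ge s(W)$, and
\[
\ell(L'/L)=\dim W,\qquad \ell(M'/L'^2)\le\ell(M/L^2)-s(W)+\dim U.
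\]
Also $e(M')\le e$. If $U=0$, $s(W)>0$ and $\dim W\le2s(W)$, then neither $w$ nor $e$ increases, while $\ell(M/L^2)$ drops. This contradicts minimality and proves (M1).

Finally, suppose that $e>0$ and $g\in(\La,W,U)$. Then
\[
G(X,Y)\in\sum Q_i(X)M+\sum l_iLM+\sum u_iM+\pi M^2\subseteq\pi M'^2,
\]
so $e(M')\le e-1$. By minimality the weight must increase strictly. It increases by at most $\dim W+2\dim U-2s(W)-4$, which proves (M3).
\end{proof}

We now study the quadrics. Until the end of the proof of Theorem \ref{finite}, $\La$ satisfies (M1), $\rho$ is its general rank, and $V\subseteq\A^n$ is the scheme that it defines. When $r>0$, we fix a nonzero $\rho\times\rho$ minor $\Delta$ of the matrix of a general member. It is a rational form of degree $\rho$ on $\La$. Condition (M1) concerns only rational subspaces, and the first task is to draw conclusions over $\kb$.

\begin{proposition}\label{rank}
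Every nonzero rational member of $\La$ has rank at least $4$. The general member of an irreducible cone of dimension $s\ge1$ in $\La_{\kb}$ has rank at least $2s+1$.
\end{proposition}

\begin{proof}
A rational form of rank at most $3$ lies in an ideal generated by two rational linear forms, since ternary forms over $k$ are isotropic. So the first assertion follows from (M1). By Lemma \ref{lin}(4) and (M1) with $W=W_\la$, we also have:
\begin{itemize}
\item[(T)] If a rational form $\la$ of rank $j$ lies on an irreducible cone of dimension $s\ge1$ in $\La_{\kb}$ whose members have rank at most $j$, then $j>2s$.
\end{itemize}
This proves the second assertion for rational linear subspaces. In particular, $\rho\ge2r+1$. For the rest we use induction on $r$. Suppose that some irreducible cone of dimension $s<r$ consists of forms of rank at most $2s$.

\emph{The case $s=1$.} The conjugates of a nonzero form of rank at most $2$ span a rational space $\La'$ with $\dim W_{\La'}\le2\dim\La'$. This contradicts (M1).

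\emph{The case $s=3$.} Here $r=4$ and $\rho\ge9$. Consider all irreducible surfaces in $\pr\La=\pr^3$ whose members have rank at most $6$. By Lemma \ref{lin}(3), each occurs in $\Delta$ with multiplicity at least $\rho-6$. Their total degree is therefore at most $\rho/(\rho-6)\le3$. If one of them is rational, then Lemma \ref{points}(1), with $h$ a suitable minor, gives a rational point on it of general rank. This contradicts (T). So the surfaces are two or three conjugate planes.

Their intersection is a rational point or line. Choose a rational form $\la$ in it of the greatest rank $j$. Then $4\le j\le6$, and $j\ge5$ if the intersection is a line. By Lemma \ref{lin}(2), every member of each plane has rank at most $6-j$ on $\ker\la$. Let $\La'$ be the restriction of $\La$ to $\ker\la$. We claim that $\dim W_{\La'}\le8-j$.

Any two of the planes span $\La_{\kb}$. If $j=6$, then $\La'=0$. If $j=5$, each plane restricts to a space of forms of rank at most one. Such a space has dimension at most one, so $\dim W_{\La'}\le2$. If $j=4$, there are three planes meeting in one point. Choosing a further point on each of their three lines of intersection, we get forms $\mu_1,\mu_2,\mu_3$ spanning $\La'_{\kb}$ such that every combination of two of them has rank at most $2$. If all three have rank at most one, then $\dim W_{\La'}\le3$. If, say, $\rk\mu_1=2$, then each of $W_{\mu_2},W_{\mu_3}$ is zero or meets $W_{\mu_1}$ nontrivially, so $\dim W_{\La'}\le4$.

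This proves the claim. Hence $\La$ lies in an ideal generated by at most $8$ rational linear forms, contrary to (M1).

\emph{The case $s=2$.} Here $r=3$ or $4$. By what we have proved, the forms of rank at most $4$ make up a set of dimension one in $\pr\La$. Let $\mathcal C$ be the union of its curves. If $r=3$, then $\deg\mathcal C\le\rho/(\rho-4)<3$ by Lemma \ref{lin}(3), so $\mathcal C$ has a rational point by the Chevalley--Warning theorem. If $r=4$, then $\mathcal C$ spans $\pr^3$ by induction, and its secant lines consist of forms of rank at most $8<\rho$. By Lemma \ref{join}, $\mathcal C$ is a union of lines through one point, and that point is rational. In both cases we have a rational point of $\mathcal C$. Its rank is exactly $4$, which contradicts (T).
\end{proof}

Let $\Sing V$ be the set of points of $V$ that lie in $\ker\la$ for some nonzero $\la\in\La_{\kb}$. We will use the following construction twice. Let $\Sigma\subseteq\Sing V$ be closed and irreducible, of codimension $c$ in $\A^n$. Choose a component of
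\[
\{(v,[\la])\in\Sigma\times\pr\La:\ v\in\ker\la\}
\]
that dominates $\Sigma$. Let $\Gamma\subseteq\pr\La$ be the closure of its image, and write $\dim\Gamma=s-1$. If $\la\in\Gamma$ is general and $j=\rk\la$, then Proposition \ref{rank} and the theorem on dimensions of fibres give
\begin{equation}\label{star}
2s+1\le j\le\codim_{\A^n}(\Sigma\cap\ker\la)\le c+s-1.
\end{equation}
When $s=1$, we have $\Sigma\subseteq\ker\la$.

\begin{proposition}\label{integral}
The scheme $V$ is a geometrically integral complete intersection of codimension $r$. It is normal if $r\le3$.
\end{proposition}

\begin{proof}
Assume $r>0$. Let $k'/k$ be a finite extension of order $q'$, and let $\psi$ be a nontrivial additive character of $k'$. Then
\[
\#V(k')=q'^{\,-r}\sum_{\la\in\La_{k'}}\ \sum_{v\in k'^n}\psi(\la(v)).
\]
The inner sum has absolute value $q'^{\,n-\rk\la/2}$. By Proposition \ref{rank}, there are $O(q'^{\,(j-1)/2})$ forms of rank $j>0$. Hence $\#V(k')=q'^{\,n-r}(1+O(q'^{\,-1/2}))$. Every component of $V$ has dimension at least $n-r$, so the Lang--Weil estimate \cite{LW54} shows that $V$ is geometrically irreducible of dimension $n-r$. In particular, it is a complete intersection, and hence Cohen--Macaulay.

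By Serre's criteria, it remains to exclude a subvariety $\Sigma\subseteq\Sing V$ with $c\le\min\{r+1,4\}$. By (\ref{star}), we would have $c\ge3$, hence $r\ge2$, and one of the following:
\begin{itemize}
\item[(i)] $\Gamma$ is a curve whose general member has rank $5$ and kernel contained in $V$;
\item[(ii)] $\Sigma=\ker\la$ for a form $\la$ of rank $j\le\min\{r+1,4\}$;
\item[(iii)] $r\ge3$, and $\Sigma$ is a hypersurface in $\ker\la$ for a form $\la$ of rank $3$.
\end{itemize}
By Lemma \ref{lin}(3), $\Delta$ has multiplicity at least $2(\rho-j)$ at a form of rank $j$ whose kernel lies in $V$. If $\La_{\kb}$ has a basis of such forms, then $\Delta$ has degree at most $2j-\rho$ in each of the corresponding coordinates. This gives $\rho\le r(2j-\rho)$. Since $\rho\ge2r+1$,
\begin{equation}\label{nobasis}
\text{there is no such basis when $(r,j)=(3,4)$ or $(4,5)$.}
\end{equation}

Consider (i), where $r\ge3$. If $r=3$, then $\Gamma$ occurs in $\Delta$ with multiplicity at least $2(\rho-5)>\rho/2$. Thus $\Gamma$ is a line and equals its conjugates. It has a rational member $\la$ of rank $5$, and $\ker\la\subseteq V$ by continuity. So $\La\subseteq(W_\la)$, contrary to (M1). If $r=4$, then by (\ref{nobasis}) the curve $\Gamma$ and its conjugates lie in a rational plane. That plane satisfies (i) with $r=3$, which we have just excluded.

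Suppose that $r=4$ in (ii) or (iii). Then $\Sigma=V$ as sets. The members of $\La_{\kb}$ whose kernel contains this set form a nonzero rational subspace. A nonzero rational member $\la$ has rank at least $4$, so $\ker\la=V$ as sets and $\rk\la=4$. Again $\La\subseteq(W_\la)$, contrary to (M1).

Consider (ii) with $r=2$ or $3$. As $V$ is irreducible and not a rational linear space by (M1), we have $j=r+1$. The conjugates of $\la$ span a rational space $\La'$, which has dimension at most $2$ by (\ref{nobasis}). Lemma \ref{lin}(1) gives $\dim W_{\La'}\le\lfloor3j/2\rfloor=2r$. Since $\La\subseteq(W_{\La'})$, this contradicts (M1).

There remains (iii) with $r=3$. Let $\phi$ be the irreducible equation of $\Sigma$ in $\ker\la$. Since $\rk\la=3$, some conjugate $\la'$ is not proportional to $\la$. Their pencil has general rank at least $5$, so $\la'$ is nonzero on $\ker\la$ by Lemma \ref{lin}(1). Let $W'$ be the restriction of $W_{\la'}$ to $\ker\la$. As $\phi$ divides $\la'|_{\ker\la}$, it is a homogeneous polynomial in the elements of $W'$. It also divides the restriction of every member of $\La$, so $\La_{\kb}\subseteq(W_\la+W_{\la'})$. If all conjugates of $\la$ lie in the pencil, then $W_\la+W_{\la'}$ is rational of dimension at most $6$, contrary to (M1).

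Otherwise there is a conjugate $\la''$ such that $\la,\la',\la''$ is a basis. Define $W''$ in the same way as $W'$. Then $\phi$ is a polynomial in the elements of $W'\cap W''$, while $\dim(W'+W'')\ge\rho-3\ge4$. Since $W'\cap W''\neq0$, one of the two spaces, say $W'$, has dimension $3$. Then $\la'|_{\ker\la}$ has rank $3$, so it is irreducible and proportional to $\phi$. This forces $W'\subseteq W''$, a contradiction.
\end{proof}

The ring $k[x]/(\La)$ need not be factorial over $\kb$. Condition (M3) allows us to factor the quartic nevertheless. We use Grothendieck's theorem:

\begin{theorem}[{\cite[XI, 3.13(ii)]{SGA2}}]\label{groth}
The punctured spectrum of a Noetherian local complete intersection of dimension at least $4$ has trivial Picard group.
\end{theorem}

\begin{proposition}\label{principal}
Let $(\La,g)$ be a minimal system with $r\le2$ and $g\in k[x]$. Then every height one prime of $\kb[x]/(\La)$ containing $g$ is principal.
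\end{proposition}

\begin{proof}
By (M3), $g\notin(\La)$, so these primes are homogeneous. Condition (M3) also gives:
\begin{itemize}
\item[(L)] The form $g$ does not vanish on any rational linear subspace of $\A^n$ that lies in $V$ and has codimension at most $2r+4$ in $\A^n$.
\end{itemize}
Suppose that a component $E$ of the divisor of $g$ on $V$ is not principal. Then $r>0$, and $E$ is not Cartier at the origin, by the graded Nakayama lemma. Let $\Sigma$ be a component of the locus where $E$ is not Cartier. Then $\Sigma\subseteq E\cap\Sing V$. Theorem \ref{groth}, applied at the generic point of $\Sigma$, gives $c=\codim_{\A^n}\Sigma\le r+3$.

Let $N$ be the common kernel of the members of $\La$, so that $V\simeq V_0\times N$. Every divisor class on $V$ is pulled back from $V_0$. The non-Cartier locus of $E$ is therefore invariant under translation by $N$. It contains the origin, so $N\subseteq E$. By (L),
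\[
\dim W_\La=\codim N\ge2r+5.
\]
If $r=1$, then $\Sigma\subseteq\Sing V=N$, which contradicts $c\le4$. Thus $r=2$, $c\le5$ and $\dim W_\La\ge9$. Take $s$, $\la$ and $j$ as in (\ref{star}).

If $s=2$, then $j=\rho\le6$. Parts (4) and (1) of Lemma \ref{lin} give $9\le\dim W_\La\le3j/2$, so $j=6$. By (\ref{star}), $\ker\la\subseteq\Sigma$. By continuity this holds for every member of rank $6$, including a rational one. That contradicts (L).

So $s=1$, $\Sigma\subseteq\ker\la$ and $j\le5$. Suppose that $\la$ has a conjugate not proportional to it. Then $9\le\dim W_\La\le2j$, so $j=5$ and $\ker\la=\Sigma\subseteq V$. But then Lemma \ref{lin}(1) gives $\dim W_\La\le7$. We may therefore take $\la$ rational, and $j\ge4$.

By (L), $\Sigma$ is not a rational linear space. Hence $j=4$, and $\Sigma$ is a hypersurface in $\ker\la$ other than a rational hyperplane. Complete $\la$ to a rational basis $\la,\mu$ of $\La$. The form $\mu|_{\ker\la}$ is nonzero by (M1), and it vanishes on $\Sigma$. So it is, up to a scalar, the equation of $\Sigma$ or the product of the equations of $\Sigma$ and its conjugate. In either case it divides $g|_{\ker\la}$. Thus $g\in(\La,W_\la)$ with $\dim W_\la=4$, contrary to (M3).
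\end{proof}

\begin{proof}[Proof of Theorem \ref{finite}]
Let $(\La,g)$ be minimal and put $B=k[x]/(\La)$. Minimality and the existence of a nonsingular zero are unaffected by a linear change of the $y_i$, by adding quadratic forms in $x$ to the $y_i$, and by changing $g$ modulo $(\La)$. After completing squares, we may assume that
\[
g=\sum_{i\le t}\alpha_iy_i^2+\sum_{i>t}b_i(x)y_i+C(x),\qquad\alpha_i\in k^\times.
\]
By (M2), $r\le t+2$. By Proposition \ref{integral} and Lemma \ref{points}(1), every form of degree at most $4$ outside $(\La)$ is nonzero at some smooth rational point of $V$.

If some $b_i\notin(\La)$, choose such a point with $b_i\ne0$ and solve $g=0$ for $y_i$. This gives a nonsingular zero. We may thus assume that all $b_i=0$.

\emph{The case $t\ge2$.} If $C\notin(\La)$, choose a smooth rational point $v$ of $V$ with $C(v)\neq0$. The form $\alpha_1y_1^2+\alpha_2y_2^2$ represents $-C(v)$, and we obtain a nonsingular zero. If $C\in(\La)$, then (M3) with $U=\langle y_1,\dots,y_t\rangle$ gives $t\ge3$. We then combine a nonzero isotropic vector of $\sum\alpha_iy_i^2$ with any smooth rational point of $V$.

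\emph{The case $t=1$.} Here $r\le3$, so $B_{\kb}$ is a normal domain. Suppose that $-C/\alpha_1$ has a square root $h$ in its fraction field. Then $h\in(B_{\kb})_2$, and the conjugates of $h$ are $\pm h$. So $h$ is a multiple of the class of a rational quadratic form $h_0$. This gives $g\in(\La,y_1,h_0)$, contrary to (M3). Therefore $B[y_1]/(g)$ is geometrically integral. It has a smooth rational point by Lemma \ref{points}(2), and this is a nonsingular zero for any values of the other $y_i$.

\emph{The case $t=0$.} Here $r\le2$ and $g=C$. By Proposition \ref{principal} and normality, we have $g=\epsilon\prod f_i^{m_i}$ in $B_{\kb}$, where $\epsilon\in\kb^\times$ and the $f_i$ are homogeneous generators of distinct prime ideals. Let $o$ be the number of conjugates of the ideal $(f_1)$, so that $o\,m_1\deg f_1\le4$.

If $o\,m_1\ge2$, then $\deg f_1\le2$. The conjugates of $f_1$ span a rational subspace of dimension at most $o$, and $g$ lies in the ideal that it generates. As $o\deg f_1\le4$, this contradicts (M3). Hence $o=m_1=1$, and we may take $f_1$ rational. Write $g=f_1h$ in $B$. Then $B/(f_1)$ is a geometrically integral complete intersection in which $h\ne0$. By Lemma \ref{points}, it has a smooth rational point with $h\neq0$; here $h$ is constant if $\deg f_1=4$. This point is a nonsingular zero of $(\La,g)$.
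\end{proof}

The main theorem now follows from a comparison of volumes.

\begin{proof}[Proof of Theorem \ref{main}]
Setting surplus variables to zero and scaling, we may assume that the quartic $F$ has $n=17$ variables and coefficients in $R$. Suppose that it has no nontrivial zero. By compactness, $|F(v)|\ge\gamma\|v\|^4$ for some $\gamma>0$. Normalise Haar measure on $K^n$ so that $R^n$ has volume one. Then there is a constant $\gamma'$, independent of $m$, such that
\begin{equation}\label{upper}
\operatorname{vol}\{v\in K^n:\ F(v)\in\pi^mR\}\le\gamma'q^{-17m/4}.
\end{equation}

Take $m$ large, and choose a minimal model with reduction $(\La,g)$. We claim that $e>0$. If $e=0$, then $F=\pi^mG(X,Y)$, so the set in (\ref{upper}) contains
\[
\Omega=\{v:\ X(v)\in R^n,\ \ Q_i(X(v))\in\pi^{a_i}R\text{ for all }i\}.
\]
The condition $X(v)\in R^n$ defines a set of volume $q^{-\ell(L/L_0)}$. By Propositions \ref{red} and \ref{integral} and Lemma \ref{points}(1), $V$ has a smooth rational point. On the corresponding residue class in $R^n$, the values of $(Q_1,\dots,Q_r)$ are uniformly distributed in $(\pi R)^r$, by Hensel's lemma. Using (\ref{4m}), we get
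\[
\operatorname{vol}\Omega\ge q^{-\ell(L/L_0)-17-\sum(a_i-1)}\ge q^{-w-17}\ge q^{-4m-17}.
\]
This contradicts (\ref{upper}) for large $m$, and proves the claim.

By Proposition \ref{red}, the system $(\La,g)$ is minimal. By Theorem \ref{finite}, it has a nonsingular zero, and Hensel's lemma lifts this zero to a solution $(\xi,\eta)$ of (\ref{ci}) over $R$. The origin is not a nonsingular zero, since $g$ has no linear terms. So $(\xi,\eta)\ne0$, and the equations $\eta_i=\pi^{-a_i}Q_i(\xi)$ give $\xi\neq0$. The vector $v$ with $X(v)=\xi$ has $Y(v)=\eta$, and hence $F(v)=\pi^{m-e}G(\xi,\eta)=0$. This contradiction proves the theorem.
\end{proof}

\appendix
\section{Lemmas}

The first two lemmas are standard.

\begin{lemma}\label{lin}
Let $\la,\mu$ be quadratic forms over $\kb$. Put $j=\rk\la$ and $\mu'=\mu|_{\ker\la}$.
\begin{enumerate}
\item If $\mu'=0$, then $\dim(W_\la+W_\mu)\le j+\frac12\rk\mu$.
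\item For general $t$, we have $\rk(\la+t\mu)\ge j+\rk\mu'$.
\item For $\rho\ge j$, every $\rho\times\rho$ minor of $\la+t\mu$ is divisible by $t^{\rho-j}$. It is divisible by $t^{2(\rho-j)}$ if $\mu'=0$.
\item If $\mu$ lies in the Zariski tangent space at $\la$ of a variety of forms of rank at most $j$, then $\mu'=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1), the image of $\ker\la$ in $\A^n/\ker\mu$ is totally isotropic for a nondegenerate form. Its codimension $\dim(W_\la\cap W_\mu)$ is therefore at least $\frac12\rk\mu$. For the rest, row and column operations over $\kb[[t]]$ turn the matrix of $\la+t\mu$ into $I_j\oplus(t\mu'+O(t^2))$, and they preserve ideals of minors. This gives (2) and (3). In (4), the minors of size $j+1$ vanish modulo $t^2$, so $\mu'=0$.
\end{proof}

\begin{lemma}\label{join}
Let $\mathcal C$ be a reduced curve that spans $\pr^3$ and whose secant lines do not cover a dense subset. Then $\mathcal C$ is a union of lines through a unique common point.
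\end{lemma}

\begin{proof}
Let $C_1,C_2$ be components that are either distinct, or equal and not a line. Their join $J$ is irreducible of dimension at most two. It contains the cone over $C_2$ with vertex at a general point of $C_1$, so it equals that cone. An irreducible surface with two distinct vertices is a plane. Thus any two components are coplanar. If some component were not a line, its plane would contain $\mathcal C$. So $\mathcal C$ consists of pairwise meeting lines that are not all coplanar, and such lines are concurrent.
\end{proof}

The next lemma combines Weil's bound for singular curves \cite{AP96} with an effective Bertini theorem. Testing irreducibility by linear relations among the expansions of branches is an idea from polynomial factorisation; see \cite{Lec07}.

\begin{lemma}\label{bertini}
Let $A$ be a geometrically integral graded $k$-algebra that is finite, free and generically \'etale over $S=k[u_0,\dots,u_b]$, where $b\ge1$ and $\deg u_i=1$. Let $\beta_1,\dots,\beta_\delta$ be a homogeneous basis, and put
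\[
D=2\sum\deg\beta_i,\qquad p_a=1-\delta+D/2.
\]
Let $h\in A$ be nonzero and homogeneous. If
\[
q>\delta(D+\deg h)+1\qquad\text{and}\qquad q+1-2p_a\sqrt q>\delta\deg h,
\]
then $\Sp A$ has a smooth rational point at which $h\ne0$.
\end{lemma}

\begin{proof}
The discriminant of $A/S$ and the norm of $h$ are nonzero forms of degrees $D$ and $\delta\deg h$. Choose a nonzero $P\in k^{b+1}$ at which neither vanishes. There are then $\delta$ branches $\phi_i\colon A\to\kb[[u-P]]$. For a vector $v$ over a field $k_1\supseteq\kb$, independent of $P$, put
\[
A_v=A\otimes_Sk_1[s,t],\qquad u=sP+tv.
\]
This algebra is free over $k_1[s,t]$ and \'etale over $(1,0)$, hence reduced. Setting $s=1$, the branches give maps $\phi_{i,v}\colon A_v\to k_1[[t]]$. Let $E_v\subseteq k_1^\delta$ consist of the vectors $(z_i)$ such that, for each basis element $\beta$, the coefficient of $t^j$ in $\sum_iz_i\phi_{i,v}(\beta)$ vanishes for $\deg\beta<j\le D$. These are linear equations whose coefficients are forms in $v$ of degree at most $D$.

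The components of $\Sp A_v$ partition the branches into nonempty sets. The sum of $\phi_{i,v}(\beta)$ over one of these sets is the trace of $\beta$ from that component, evaluated at $s=1$. That trace is a form of degree $\deg\beta$ in $s,t$. So the indicator vector of each set lies in $E_v$. In particular, $(1,\dots,1)\in E_v$, and $A_v$ is a domain if $\dim E_v=1$.

Conversely, suppose that $A_v$ is a domain, and let $z\in E_v$ have $z_1=0$. By the definition of $E_v$, there is a graded $k_1[s,t]$-linear map $\tau\colon A_v\to k_1[s,t]$ such that
\[
\tau(a)(1,t)\equiv\sum_iz_i\phi_{i,v}(a)\pmod{t^{D+1}}\qquad\text{for all }a\in A_v.
\]
The determinant of the matrix $(\tau(\beta_i\beta_j))$ is a form of degree $D$. At $s=1$ it is congruent to $\det(\phi_{i,v}(\beta_j))^2\prod z_i=0$ modulo $t^{D+1}$, so it is zero. A nonzero linear functional on a finite field extension defines a nondegenerate pairing. Hence $\tau=0$, and setting $t=0$ gives $z=0$. Thus $\dim E_v=1$.

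If the coordinates of $v$ are indeterminates, then $\kb(v,s,t)=\kb(u,s,t)$ is purely transcendental over $\kb(u)$, so $A_v$ is a domain. The equations for $E_v$ therefore have a nonzero minor of size $\delta-1$. Its degree in $v$ is at most $(\delta-1)D$. By the bound on $q$, it is nonzero at some $v\in k^{b+1}$ independent of $P$.

For this $v$, the scheme $Z=\Proj A_v$ is a geometrically integral curve defined over $k$. The direct image of its structure sheaf on $\pr^1$ is $\bigoplus\mathcal O(-\deg\beta_i)$, so its arithmetic genus is $p_a$. If its normalisation has genus $p_g$, then at most $2(p_a-p_g)$ points of the normalisation lie over singular points. By Weil's bound, $Z$ has at least
\[
q+1-2p_g\sqrt q-2(p_a-p_g)\ge q+1-2p_a\sqrt q
\]
smooth rational points. The form $h$ vanishes at no more than $\delta\deg h$ points of $Z$. Any remaining smooth rational point lifts to a smooth rational point of $\Sp A_v$. Since $A_v$ is cut out of $A$ by a regular sequence, $\Sp A$ is smooth there too.
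\end{proof}

\begin{lemma}\label{points}
Let $A$ be a geometrically integral graded complete intersection over $k$, of dimension at least $2$.
\begin{enumerate}
\item Suppose that $A$ is defined, in variables of degree one, by at most four quadrics, or by at most two quadrics and one form of degree at most $3$. If $h\in A$ is nonzero and homogeneous of degree at most $6$, then $\Sp A$ has a smooth rational point with $h\neq0$.
\item Suppose that $A$ is defined, in variables of degree one, by at most two quadrics and a quartic. Alternatively, suppose that $A=B[y]/(y^2-C)$, where $B$ is a complete intersection of at most three quadrics and $C\in B_4$. Then $\Sp A$ has a smooth rational point.
\end{enumerate}
\end{lemma}

\begin{proof}
First let $A$ be a complete intersection of forms of degrees $d_i$ in variables of degree one. Put $\delta=\prod d_i\le16$ and $b+1=\dim A$. We want linear forms $u_0,\dots,u_b$ with no common zero on $\Proj A$, and with independent differentials at a chosen smooth geometric point of $\Sp A$. These conditions say that a certain nonzero polynomial does not vanish, namely the product of a resultant and a determinant. It has degree $\delta+1<q$ in the coefficients of each $u_i$, so the $u_i$ can be chosen rational.

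Then $A$ is finite and generically \'etale over $k[u]$. It is free because it is Cohen--Macaulay. The degrees of a basis have generating function $\prod(1+T+\dots+T^{d_i-1})$, so $D=\delta\sigma$ with $\sigma=\sum(d_i-1)$. For $A=B[y]/(y^2-C)$, apply this construction to $B$ and adjoin $y$. The extension is separable because $q$ is odd. It doubles $\delta$ and increases $\sigma$ by $2$.

In all cases $\delta\le16$ and $p_a=1+\delta(\sigma-2)/2$. In (1), we have $\sigma\le4$, $p_a\le17$ and $\delta\deg h\le96$. In (2), we take $h=1$ and have $\sigma\le5$ and $p_a\le25$. For $q\ge2500$,
\[
q>16\cdot80+1,\qquad q+1-34\sqrt q>96,\qquad q+1-50\sqrt q>0.
\]
So Lemma \ref{bertini} applies.
\end{proof}

\begin{thebibliography}{HB10c}

\bibitem[AK65]{AK65} J. Ax and S. Kochen, \emph{Diophantine problems over local fields. I}, Amer. J. Math. \textbf{87} (1965), 605--630.

\bibitem[AP96]{AP96} Y. Aubry and M. Perret, \emph{A Weil theorem for singular curves}, Arithmetic, geometry and coding theory (Luminy, 1993), de Gruyter, 1996, 1--7.

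\bibitem[BL59]{BL59} B. J. Birch and D. J. Lewis, \emph{$p$-adic forms}, J. Indian Math. Soc. \textbf{23} (1959), 11--32.

\bibitem[Bro78]{Bro78} S. S. Brown, \emph{Bounds on transfer principles for algebraically closed and complete discretely valued fields}, Mem. Amer. Math. Soc. \textbf{15} (1978), no. 204.

\bibitem[Dum17]{Dum17} J. H. Dumke, \emph{$p$-adic zeros of quintic forms}, Math. Comp. \textbf{86} (2017), 2469--2478.

\bibitem[DW26]{DW26} R. Dietmann and T. D. Wooley, \emph{Systems of cubic forms: semistability, minimal models and local solubility}, arXiv:2612.43720.

\bibitem[HB10a]{HB10a} D. R. Heath-Brown, \emph{Zeros of $p$-adic forms}, Proc. Lond. Math. Soc. \textbf{100} (2010), 560--584.

\bibitem[HB10b]{HB10b} D. R. Heath-Brown, \emph{Zeros of systems of $p$-adic quadratic forms}, Compos. Math. \textbf{146} (2010), 271--287.

\bibitem[HB10c]{HB10c} D. R. Heath-Brown, \emph{Artin's conjecture on zeros of $p$-adic forms}, Proceedings of the International Congress of Mathematicians (Hyderabad, 2010), Vol. II, 249--257.

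\bibitem[Kol97]{Kol97} J. Koll\'ar, \emph{Polynomials with integral coefficients, equivalent to a given polynomial}, Electron. Res. Announc. Amer. Math. Soc. \textbf{3} (1997), 17--27.

\bibitem[Lec07]{Lec07} G. Lecerf, \emph{Improved dense multivariate polynomial factorization algorithms}, J. Symbolic Comput. \textbf{42} (2007), 477--494.

\bibitem[Lew52]{Lew52} D. J. Lewis, \emph{Cubic homogeneous polynomials over $p$-adic number fields}, Ann. of Math. \textbf{56} (1952), 473--478.

\bibitem[LL65]{LL65} R. R. Laxton and D. J. Lewis, \emph{Forms of degrees $7$ and $11$ over $p$-adic fields}, Proc. Sympos. Pure Math. \textbf{8} (1965), 16--21.

\bibitem[LW54]{LW54} S. Lang and A. Weil, \emph{Number of points of varieties in finite fields}, Amer. J. Math. \textbf{76} (1954), 819--827.

\bibitem[LY96]{LY96} D. B. Leep and C. C. Yeomans, \emph{Quintic forms over $p$-adic fields}, J. Number Theory \textbf{57} (1996), 231--241.

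\bibitem[SGA2]{SGA2} A. Grothendieck, \emph{Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux}, North-Holland, 1968.

\bibitem[Sha81]{Sha81} J. Shah, \emph{Degenerations of $K3$ surfaces of degree $4$}, Trans. Amer. Math. Soc. \textbf{263} (1981), 271--308.

\bibitem[Ter66]{Ter66} G. Terjanian, \emph{Un contre-exemple \`a une conjecture d'Artin}, C. R. Acad. Sci. Paris S\'er. A-B \textbf{262} (1966), A612.

\bibitem[Woo08]{Woo08} T. D. Wooley, \emph{Artin's conjecture for septic and unidecic forms}, Acta Arith. \textbf{133} (2008), 25--35.

\end{thebibliography}

\end{document}
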